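# The Kato square root property for fractional and classical elliptic operators on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kato square root property for $-\operatorname{div}^\alpha(\mu\nabla^\alpha)$, $0<\alpha\le1$, with bounded measurable complex elliptic coefficients and Dirichlet conditions on an arbitrary open subset of $\mathbb R^d$. The constants do not depend on the set. We also show that the abstract Kato property is preserved when the order of the operator is changed. On $\mathbb R^d$ this gives the estimate for every $\alpha>0$, with constants that stay bounded as $\alpha\to0$.

## 1. Results

Let $d\ge1$, and let $\mu:\mathbb R^d\to\mathbb C^{d\times d}$ be measurable with
$$\operatorname{Re}\mu(x)\xi\cdot\bar\xi\ge\lambda|\xi|^2,\qquad |\mu(x)\xi|\le\Lambda|\xi|,\qquad 0<\lambda\le\Lambda.$$
The Riesz fractional gradient $\nabla^\alpha$ is the Fourier multiplier with symbol $i\xi|\xi|^{\alpha-1}$, so $\nabla^1=\nabla$. For an open set $\Omega$, let $V^\alpha(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^\alpha(\mathbb R^d)$. Let $L_{\alpha,\Omega}$ be the maximal accretive operator in $L^2(\Omega)$ associated with the form
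$$\int_{\mathbb R^d}\mu\nabla^\alpha u\cdot\overline{\nabla^\alpha v}\,dx,\qquad u,v\in V^\alpha(\Omega).$$
For $\alpha<1$ this is the exterior Dirichlet problem. For $\alpha=1$ it is the usual Dirichlet problem on $H^1_0(\Omega)$.

### Previous results

- For $\alpha=1$ and $\Omega=\mathbb R^d$, the Kato property is due to Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [1].
- Haardt [11] proved it for $\alpha\in[\alpha_0,1)$ and $\Omega=\mathbb R^d$, with constants depending on $\alpha_0>0$.
- For $\alpha=1$ with Dirichlet conditions, Auscher and Tchamitchian [2] treated Lipschitz domains. Egert, Haller-Dintelmann and Tolksdorf [9] weakened the geometric hypotheses. Bechtel, Egert and Haller-Dintelmann [4] require only an Ahlfors–David regular boundary.

The case $\alpha=1$ on arbitrary open sets was announced in the 2019 preprint [3], by a different method. To my knowledge that preprint was withdrawn. The paper [4] calls the problem on general open sets wide open, and [5], from 2024, describes [4] as the state of the art. Nothing from [3] is used here.

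### New results

**Theorem 1.** *Let $0<\alpha_0\le\alpha\le1$ and let $\Omega\subset\mathbb R^d$ be any open set. Then $\operatorname{dom}L_{\alpha,\Omega}^{1/2}=V^\alpha(\Omega)$, and*
$$C^{-1}\|\nabla^\alpha u\|_{L^2(\mathbb R^d)}\le\|L_{\alpha,\Omega}^{1/2}u\|_{L^2(\Omega)}\le C\|\nabla^\alpha u\|_{L^2(\mathbb R^d)}\qquad(u\in V^\alpha(\Omega)),$$
*where $C$ depends only on $d,\alpha_0,\lambda,\Lambda$.*

The main theorem of [11] is the case $\Omega=\mathbb R^d$, $\alpha<1$.

For the second result, let $S$ be a positive injective self-adjoint operator in a Hilbert space. Let $B$ satisfy $\operatorname{Re}\langle Bf,f\rangle\ge\lambda\|f\|^2$ and $\|B\|\le\Lambda$. Write $SBS$ for the operator of the form $\langle BSu,Sv\rangle$. We say that it has the *Kato property with constant $C_*$* if $\operatorname{dom}(SBS)^{1/2}=\operatorname{dom}S$ and
$$C_*^{-1}\|Su\|\le\|(SBS)^{1/2}u\|\le C_*\|Su\|.$$

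**Theorem 2.** *Let $\phi:(0,\infty)\to(0,\infty)$ be nondecreasing, with $\phi(2r)\le N\phi(r)$. If $SBS$ has the Kato property with constant $C_*$, then $\phi(S)B\phi(S)$ has it with constant $C(\lambda,\Lambda)\,C_*^2\,(2+\log_2N)^{1/2}$.*

**Corollary 3.** *For every $\alpha\in(0,\infty)$ we have $\operatorname{dom}L_{\alpha,\mathbb R^d}^{1/2}=H^\alpha(\mathbb R^d)$. With $C=C(d,\lambda,\Lambda)$,*
$$\frac{\|\nabla^\alpha u\|_2}{C\sqrt{1+\alpha}}\le\|L_{\alpha,\mathbb R^d}^{1/2}u\|_2\le C\sqrt{1+\alpha}\,\|\nabla^\alpha u\|_2 .$$
*The same holds on every open set for the spectral fractional gradient $\nabla(-\Delta_\Omega)^{(\alpha-1)/2}$, with form domain $\operatorname{dom}(-\Delta_\Omega)^{\alpha/2}$. Here $\Delta_\Omega$ is the Dirichlet Laplacian.*

Thus the constants in [11] can be taken independent of $\alpha_0$.

### Method

The difficulty on an arbitrary open set is that mollification destroys the Dirichlet condition. Proposition 4.1 shows that the resulting defect is square summable over scales. A known type of Hardy inequality controls defects of size $c$, where $c$ is the local capacity of the complement. The energy estimate bounds our defect only by $c^{1/2}$. The main new step, Lemma 3.2, closes this gap by a recursion over scales for equilibrium charges, measured in a negative Sobolev space with exponent $p<2$.

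Section 5 then follows the $T(b)$ scheme of [1], with polynomial off-diagonal decay as in [11]. The proof of Theorem 2, in Section 6, is independent of Sections 3–5.

## 2. Preliminaries

In Sections 2–5, the constants in $\lesssim$ and $C$ depend only on $d,\alpha_0,\lambda,\Lambda$. Constants $C_\varepsilon$ may also depend on $\varepsilon$. The norm $\|\cdot\|$ is that of $L^2(\mathbb R^d)$, and functions on $\Omega$ are extended by zero. Write
$$D=\nabla^\alpha,\qquad V=V^\alpha(\Omega),\qquad L=L_{\alpha,\Omega},\qquad Z=\mathbb R^d\setminus\Omega.$$
Let $\mathcal L=D^*\mu D$ be the weak operator on the whole space. Put $\mathcal A_t=t^{-2\alpha}+\mathcal L$ and $\mathcal A=\mathcal A_1$.

The scale $t$ always ranges over $2^{\mathbb Z}$, and $\mathcal D_t$ is the set of dyadic cubes of side $t$. The concentric dilates $2Q,3Q$ are taken closed. Fix smooth partitions of unity $(\eta_Q)_{Q\in\mathcal D_t}$, consisting of translates and dilates of one nonnegative function, with $\operatorname{supp}\eta_Q\subset2Q$. Our hypotheses are dilation invariant, so an estimate proved at $t=1$ rescales to every $t$.

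**Square functions.** Every injective maximal accretive operator $L$ in a Hilbert space satisfies McIntosh's estimate
$$\|f\|^2\simeq\int_0^\infty\|(rL)^{1/2}(1+rL)^{-1}f\|^2\,\frac{dr}r$$
with absolute constants [12, Ch. 7]. The operators $(1+rL)(1+r'L)^{-1}$ are uniformly bounded for $r\simeq r'$. Hence
$$\|L^{1/2}u\|^2\simeq\sum_tt^{-2\alpha}\|u-(1+t^{2\alpha}L)^{-1}u\|^2\qquad(u\in\operatorname{dom}L).\tag{2.1}$$

**The mollifier.** Let $P_t$ be convolution with the probability density proportional to $e^{-|x|/t}$. Its symbol is $(1+t^2|\xi|^2)^{-(d+1)/2}$. From the kernel and from Plancherel's theorem,
$$P_t|u|(x)\le e^{|x-y|/t}P_t|u|(y),\qquad t|\nabla P_tu|\le P_t|u|,\tag{2.2}$$
$$\sum_tt^{-2\alpha}\|u-P_tu\|^2\lesssim\|Du\|^2.\tag{2.3}$$

**Sobolev spaces.** For $1<r<\infty$, let $X_t^r$ be the Bessel potential space $H^{\alpha,r}(\mathbb R^d)$ with norm $\|(t^{-\alpha}f,Df)\|_{L^r}$. Let $Y_t^r$ be the antidual of $X_t^{r'}$. We omit $t$ when $t=1$. By Mikhlin's theorem, the norms of $X^r$ and $Y^r$ are equivalent to $\|(1-\Delta)^{\pm\alpha/2}f\|_r$, uniformly in $\alpha$.

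**Commutators.** For $\alpha<1$ we have (see [11, §2])
$$Df(x)=c_{d,\alpha}\int\frac{(y-x)(f(y)-f(x))}{|x-y|^{d+\alpha+1}}\,dy,\qquad 0<c_{d,\alpha}\le C(d)(1-\alpha).$$
Let $k$ be the measure $c_{d,\alpha}\min(|x|,1)|x|^{-d-\alpha}dx$ if $\alpha<1$, and the unit mass at $0$ if $\alpha=1$. Its total mass is $\lesssim1$. If $\zeta$ is bounded, Lipschitz and supported in $E$, then
$$|[D,\zeta]f|\lesssim\|\zeta\|_{W^{1,\infty}}\,k_Ef,\qquad k_Ef:=1_E(k*|f|)+k*(1_E|f|).\tag{2.4}$$
The adjoint of $[D,\zeta]$ obeys the same bound. In particular, $\zeta$ multiplies $X^r$ and $Y^r$. Bounded overlap and Young's inequality give
$$\sum_{Q\in\mathcal D_1}\|k_{3Q}f\|_r^r\lesssim_r\|f\|_r^r,\qquad\text{and hence}\qquad\sum_{Q\in\mathcal D_t}\|\eta_Qf\|_{X_t^r}^r\lesssim_r\|f\|_{X_t^r}^r.\tag{2.5}$$

Let $G=\mathcal A^{-1}:Y^2\to X^2$, which exists by the Lax–Milgram lemma.

**Lemma 2.1.** *There is $q\in(2,3]$, depending only on $d,\alpha_0,\lambda,\Lambda$, such that the following hold with $p=q'$ and $s=4d/\alpha_0>q$.*

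(a) *$X^p\subset L^2\cap L^q$ and $X^2\subset L^q$, with uniform bounds.*

(b) *$\|G\nu\|_{X^r}\lesssim\|\nu\|_{Y^r}$ for $r\in\{p,q\}$ and $\nu\in Y^2\cap Y^r$.*

(c) *$\|[\mathcal L,\zeta]h\|_{Y^q}\lesssim\|\zeta\|_{W^{1,\infty}}\|h\|_{X^p}$ for $\zeta\in C_c^\infty$ and $h\in X^2\cap X^p$.*

(d) *For $Q\in\mathcal D_1$, let $\zeta_Q$ be smooth and supported in $3Q$, and let $h_Q\in X^2\cap X^p$. Then for $g\in X^2$,*
$$\sum_Q|\langle[\mathcal L,\zeta_Q]h_Q,g\rangle|\lesssim\Big(\sum_Q\|\zeta_Q\|_{W^{1,\infty}}^2\|h_Q\|_{X^p}^2\Big)^{1/2}\|g\|_{X^2}.$$

(e) *$\|wz\|_{X^2}\lesssim\|w\|_{X^2}\|z\|_{X^s}$ for $w\in X^2$ and $z\in C_c^\infty$.*

*Proof.* Part (a) is Sobolev embedding, valid once $1/p-1/q<\alpha_0/d$.

Part (b) is Meyers' argument [14]. Put $Tf=(f,Df)$, $M=\operatorname{diag}(1,\mu)$ and $\mathbb P=T(T^*T)^{-1}T^*$. Fix $\tau=\tau(\lambda,\Lambda)>0$ with $\|1-\tau M\|_\infty\le1-c(\lambda,\Lambda)<1$. Then $f=G\nu$ satisfies
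$$Tf=\mathbb P(1-\tau M)Tf+\tau T(T^*T)^{-1}\nu.$$
The operator $\mathbb P$ is an orthogonal projection in $L^2$ and a Mikhlin multiplier, uniformly in $\alpha$. By Riesz–Thorin, its $L^r$ norm is at most $1+o(1)$ as $r\to2$. For $q$ close to $2$, the Neumann series therefore converges in both $L^2$ and $L^r$.

For (c), apply (2.4) and (a) to the identity
$$\langle[\mathcal L,\zeta]h,g\rangle=\langle\mu[D,\zeta]h,Dg\rangle-\langle\mu Dh,[D,\bar\zeta]g\rangle.$$
The same identity bounds the $Q$th term in (d) by
$$C\|\zeta_Q\|_{W^{1,\infty}}\big(\|h_Q\|_2\|k_{3Q}Dg\|_2+\|Dh_Q\|_p\|k_{3Q}g\|_q\big).$$
By (a) and (2.5), $\sum_Q\|g(\cdot-y)\|_{L^q(3Q)}^2\lesssim\|g\|_{X^2}^2$ for every $y$. Minkowski's inequality with respect to $k(dy)$ then gives $\sum_Q\|k_{3Q}g\|_q^2\lesssim\|g\|_{X^2}^2$. Together with (2.5) and Cauchy–Schwarz, this proves (d).

For (e), use the embeddings $X^s\subset C^{\alpha_0/2}$ and $X^2\subset L^{2s/(s-2)}$. They bound $wz$, $zDw$ and $wDz$ in $L^2$. For $\alpha<1$, the $L^2$ norm of the remainder $D(wz)-zDw-wDz$ is at most
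$$c_{d,\alpha}\int\frac{\|w(\cdot+y)-w\|_2\|z(\cdot+y)-z\|_\infty}{|y|^{d+\alpha}}dy\lesssim\|w\|_{X^2}\|z\|_{X^s}\int\frac{\min(1,|y|)^{\alpha+\alpha_0/2}}{|y|^{d+\alpha}}dy.$$
The last integral is uniformly bounded. ∎

**Capacity.** For compact $K$, set
$$\operatorname{cap}K=\inf\{\|w\|_{X^2}^2:\ 0\le w\le1,\ w=1\text{ a.e. near }K\}.$$
This is the capacity of the regular Dirichlet form $\langle Du,Dv\rangle$, whose generator is $(-\Delta)^\alpha$. We use three standard facts [10, §§1.4, 2.1, 2.2].

- $\|D\Phi(u)\|\le\operatorname{Lip}(\Phi)\|Du\|$ if $\Phi(0)=0$.
- $\langle Dg,Dg_+\rangle\ge\|Dg_+\|^2$ for real $g\in X^2$.
- There is $w\in X^2$ with $0\le w\le1$ such that $(1+(-\Delta)^\alpha)w$ is a positive measure on $K$ of mass $\operatorname{cap}K$. It is called the *capacitary potential* of $K$.

## 3. Equilibrium charges

For closed $K$, let $V_K$ be the closure of $C_c^\infty(\mathbb R^d\setminus K)$ in $X^2$. Thus $V_Z=V$. A distribution in $Y^2$ annihilates $V_K$ exactly when it is supported in $K$. If $K$ is compact, every element of $X^2$ that vanishes near $K$ lies in $V_K$, by truncation at infinity and mollification.

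By Lax–Milgram, each $f\in X^2$ determines a unique $H_{K,t}f\in f+V_K$ such that $\mathcal A_tH_{K,t}f$ is supported in $K$. The operator $H_{K,t}$ is linear and bounded, and it vanishes on $V_K$. Write $H_K=H_{K,1}$. Coercivity gives
$$\|H_Kf\|_{X^2}^2\lesssim|\langle\mathcal AH_Kf,f\rangle|,\qquad\text{so}\qquad\|H_Kf\|_{X^2}\lesssim\|f\|_{X^2}.\tag{3.1}$$

Call $K$ *admissible* if it is a compact subset of $3Q$ for some $Q\in\mathcal D_1$. Then $\operatorname{cap}K\lesssim1$. Take $\chi\in C_c^\infty$ equal to $1$ near $K$, and define
$$h_K=H_K\chi,\qquad\nu_K=\mathcal Ah_K,\qquad m(K)=\|\nu_K\|_{Y^p}.$$
These do not depend on $\chi$, and they vanish if $K=\emptyset$. The *equilibrium charge* $\nu_K$ is a distribution supported in $K$. We do not assume it is a measure.

**Lemma 3.1.** *There is $\sigma=\sigma(q,s)>0$ such that, for admissible $K$ with $c=\operatorname{cap}K$,*
$$\|\nu_K\|_{Y^{s'}}\lesssim c,\qquad\|h_K\|_{X^p}\lesssim m(K)\lesssim c^{1/2},\tag{3.2}$$
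$$\|\mathcal AH_Kz\|_{Y^p}\lesssim c^{2\sigma}\|z\|_{X^q}\qquad(z\in X^2\cap X^q).\tag{3.3}$$

*Proof.* Let $\nu\in Y^2$ be supported in $K$, and let $w$ be a competitor for $\operatorname{cap}K$. For $z\in C_c^\infty$ we have $\langle\nu,z\rangle=\langle\nu,wz\rangle$. Lemma 2.1(e) gives the first of the inequalities
$$\|\nu\|_{Y^{s'}}\lesssim c^{1/2}\|\nu\|_{Y^2},\qquad\|\nu\|_{Y^p}\lesssim c^\sigma\|\nu\|_{Y^2}.\tag{3.4}$$
The second follows from Hölder's inequality for $(1-\Delta)^{-\alpha/2}\nu$, since $s'<p<2$.

As $h_K=H_Kw$, (3.1) gives $\|\nu_K\|_{Y^2}\lesssim c^{1/2}$. Now (3.2) follows from (3.4) and Lemma 2.1(b).

For $\nu=\mathcal AH_Kz$, (3.1) and (3.4) give
$$\|\nu\|_{Y^p}^2\lesssim c^{2\sigma}\|\nu\|_{Y^2}^2\lesssim c^{2\sigma}\|\nu\|_{Y^p}\|z\|_{X^q}.$$
This proves (3.3). ∎

Now let $K\subset3Q$ be compact with $Q\in\mathcal D_t$. Put $h_{K,t}=H_{K,t}\chi$ and $\nu_{K,t}=\mathcal A_th_{K,t}$. Define
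$$c_t(K)=t^{2\alpha-d}\inf_w\|w\|_{X_t^2}^2,\qquad m_t(K)=t^{\alpha-d/p}\|\nu_{K,t}\|_{Y_t^p},$$
where $w$ ranges over the competitors for $\operatorname{cap}K$. These numbers equal $\operatorname{cap}(t^{-1}K)$ and $m(t^{-1}K)$, the latter computed with the coefficients $\mu(t\,\cdot)$.

We will patch potentials together as follows. If $E$ is closed, $\zeta\in C_c^\infty$ and $E\cap\operatorname{supp}\zeta\subset K$, then
$$\zeta(h_{K,t}-1)\in V_E.\tag{3.5}$$
Indeed, we may take $\chi=1$ on $\operatorname{supp}\zeta$, and multiplication by $\zeta$ maps $V_K$ into $V_E$.

**Lemma 3.2 (passing to a smaller scale).** *For every dyadic $\varepsilon\le1/2$ there is $\delta>0$, depending only on $\varepsilon,d,\alpha_0,\lambda,\Lambda$, with the following property. Let $K$ be admissible with $c=\operatorname{cap}K\le\delta$, and put $K_I=K\cap3I$ for $I\in\mathcal D_\varepsilon$. Then*
$$\varepsilon^d\sum_Ic_\varepsilon(K_I)\le C\varepsilon^{2\alpha}c,\tag{3.6}$$
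$$m(K)\le C_\varepsilon c+C\varepsilon^{-\alpha}M,\qquad\text{where }M=\Big(\varepsilon^d\sum_Im_\varepsilon(K_I)^p\Big)^{1/p}.\tag{3.7}$$

*Proof of (3.6).* Let $w$ be a competitor for $K$ with $\|w\|_{X^2}^2\le2\delta$. Then $\tilde w=(2w-1)_+$ is also a competitor. It satisfies $\|D\tilde w\|\le2\|Dw\|$ and
$$\|\tilde w\|^2\le|\{w>1/2\}|\le2^q\|w\|_q^q\lesssim\delta^{q/2-1}\|w\|_{X^2}^2.$$
If $\delta^{q/2-1}\le\varepsilon^2$, it follows that $\|\tilde w\|_{X_\varepsilon^2}\lesssim\|w\|_{X^2}$.

Multiplying $\tilde w$ by the sum of the $\eta_{I'}$ with $I'\in\mathcal D_\varepsilon$ and $3I'\cap3I\ne\emptyset$ gives a competitor for $K_I$. So (2.5) yields $\varepsilon^{d-2\alpha}\sum_Ic_\varepsilon(K_I)\lesssim\|w\|_{X^2}^2$. Take the infimum over $w$.

*Proof of (3.7).* All sums run over the at most $C\varepsilon^{-d}$ cubes with $K_I\ne\emptyset$. Write $h_I=h_{K_I,\varepsilon}$ and $\nu_I=\nu_{K_I,\varepsilon}$, and set
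$$\tilde h=\sum_I\eta_Ih_I,\qquad\tilde\nu=\sum_I\eta_I\nu_I.$$
Since $\sum_I\eta_I=1$ near $K$, (3.5) gives $H_K\tilde h=h_K$. Moreover,
$$\mathcal A\tilde h=\tilde\nu+f,\qquad f=\sum_I\big([\mathcal L,\eta_I]h_I+(1-\varepsilon^{-2\alpha})\eta_Ih_I\big).$$
By Lemma 2.1(a),(c) and the rescaled (3.2),
$$\|f\|_{Y^q}\le C_\varepsilon\sum_I\|h_I\|_{X^p}\le C_\varepsilon M.$$

Because $\tilde\nu$ is supported in $K$, we have $H_KG\tilde\nu=G\tilde\nu$. Applying $\mathcal AH_K$ to $\tilde h=G\tilde\nu+Gf$ gives $\nu_K=\tilde\nu+\mathcal AH_KGf$. By (3.3) and Lemma 2.1(b),
$$\|\nu_K-\tilde\nu\|_{Y^p}\le C_\varepsilon\delta^{2\sigma}M\le M\tag{3.8}$$
if $\delta$ is small enough.

It remains to estimate $\tilde\nu$. Let $z\in C_c^\infty$ with $\|z\|_{X^q}\le1$, and split it as $z_1=P_\varepsilon z$, $z_2=z-z_1$. Young's inequality gives $\|z_1\|_{X^s}\le C_\varepsilon$. Mikhlin's theorem gives $\|z_2\|_q\lesssim\varepsilon^\alpha\|Dz\|_q$, so $\|z_2\|_{X_\varepsilon^q}\le C$.

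By the first bound in (3.2), rescaled, and by (3.6),
$$|\langle\tilde\nu,z_1\rangle|\le C_\varepsilon\sum_Ic_\varepsilon(K_I)\le C_\varepsilon c.$$
By Hölder's inequality and (2.5),
$$|\langle\tilde\nu,z_2\rangle|\le\Big(\sum_I\|\nu_I\|_{Y_\varepsilon^p}^p\Big)^{1/p}\Big(\sum_I\|\eta_Iz_2\|_{X_\varepsilon^q}^q\Big)^{1/q}\le C\varepsilon^{-\alpha}M.$$
Together with (3.8), these prove (3.7). ∎

For $Q\in\mathcal D_t$, put $c_Q=c_t(Z\cap3Q)$ and $m_Q=m_t(Z\cap3Q)$. Let $\theta=1-2/q\in(0,1/3]$, so that
$$\frac1p=\theta+\frac{1-\theta}2.$$
Define $n_Q$ to be the least nonnegative number such that
$$m_t(K)\le c_t(K)^\theta\,n_Q^{1-\theta}\qquad\text{for all compact }K\subset Z\cap3Q.$$
By (3.2) and $\theta<1/2$, this number is finite, and
$$n_Q\lesssim1,\qquad m_Q\le c_Q+n_Q,\qquad n_Q=0\ \text{ if }Z\cap3Q=\emptyset.\tag{3.9}$$

**Lemma 3.3.** *For dyadic $\varepsilon\le1/2$ and $Q\in\mathcal D_t$,*
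$$n_Q\le C_\varepsilon c_Q+C\varepsilon^{\alpha_0\theta-\alpha}\Big(\varepsilon^d\sum_{I\in\mathcal D_{\varepsilon t},\ 3I\cap3Q\neq\emptyset}n_I^2\Big)^{1/2}.$$

*Proof.* Take $t=1$, and denote the last square root by $\mathcal N$. Let $K\subset Z\cap3Q$ be compact and $c=\operatorname{cap}K$. If $c=0$, then $m(K)=0$. Otherwise we must bound $(m(K)c^{-\theta})^{1/(1-\theta)}$.

If $c>\delta$, this quantity is at most $C\le C\delta^{-1}c_Q$.

If $c\le\delta$, insert $m_\varepsilon(K_I)\le c_\varepsilon(K_I)^\theta n_I^{1-\theta}$ into (3.7). Hölder's inequality and (3.6) give
$$m(K)\le C_\varepsilon c+C\varepsilon^{-\alpha}(\varepsilon^{2\alpha}c)^\theta\mathcal N^{1-\theta}.$$
Hence
$$(m(K)c^{-\theta})^{1/(1-\theta)}\le C_\varepsilon c+C\varepsilon^{-\alpha+\alpha\theta/(1-\theta)}\mathcal N.$$
Finally, $c\le c_Q$ and $\alpha\theta/(1-\theta)\ge\alpha_0\theta$. ∎

## 4. The boundary estimate

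**Proposition 4.1.** *For every $u\in V$,*
$$\sum_tt^{-2\alpha}\|H_{Z,t}P_tu\|^2\lesssim\|Du\|^2.$$

By density and Fatou's lemma, we may assume $u\in C_c^\infty(\Omega)$. Put $U=|u|$, so that $U\in V$ and $\|DU\|\le\|Du\|$. For $Q\in\mathcal D_t$, let $\beta_Q=\|P_tU\|_{L^2(Q)}$. Define
$$a_t^2=t^{-2\alpha}\sum_{Q\in\mathcal D_t}n_Q^2\beta_Q^2,\qquad b_t^2=t^{-2\alpha}\sum_{Q\in\mathcal D_t}c_Q^2\beta_Q^2.$$
The proposition follows at once from the next three lemmas.

**Lemma 4.2.** $t^{-\alpha}\|H_{Z,t}P_tu\|\lesssim a_t+b_t$.

*Proof.* Take $t=1$. Put $\zeta_Q=\eta_QP_1u$, and write $h_Q,\nu_Q$ for $h_{Z\cap3Q},\nu_{Z\cap3Q}$. By (2.2), $\|\zeta_Q\|_{W^{1,\infty}}\lesssim\beta_Q$.

The numbers $\beta_Q$ decay exponentially, so $\tilde h=\sum_Q\zeta_Qh_Q$ converges in $X^2$. By (3.5), $\tilde h-P_1u\in V$. Therefore $g=\tilde h-H_ZP_1u$ lies in $V$.

The distributions $\mathcal AH_ZP_1u$ and $\zeta_Q\nu_Q$ are supported in $Z$, so they annihilate $g$. By Lemma 2.1(d) and (3.2),
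$$\|g\|_{X^2}^2\lesssim|\langle\mathcal Ag,g\rangle|=\Big|\sum_Q\langle[\mathcal L,\zeta_Q]h_Q,g\rangle\Big|\lesssim\Big(\sum_Qm_Q^2\beta_Q^2\Big)^{1/2}\|g\|_{X^2}.$$
Bounded overlap and $\|h_Q\|\lesssim\|h_Q\|_{X^p}\lesssim m_Q$ also give $\|\tilde h\|^2\lesssim\sum_Qm_Q^2\beta_Q^2$. Now use $H_ZP_1u=\tilde h-g$ and $m_Q\le c_Q+n_Q$. ∎

The next lemma is a capacitary Hardy inequality. Inequalities of this type on arbitrary open sets are due to Chen, Xiao, Yang, Yuan and Zhang [6]. See [7] for fractional versions, and Hara [13] for a version integrated over scales and proved with resolvents. We prove the form we need.

**Lemma 4.3.** $\sum_tb_t^2\lesssim\|DU\|^2$.

*Proof.* Let $A=(-\Delta)^\alpha$, and let $A_\Omega$ be its self-adjoint realization with form domain $V$. Put
$$J_t=(1+t^{2\alpha}A)^{-1},\qquad J_t^\Omega=(1+t^{2\alpha}A_\Omega)^{-1}1_\Omega.$$
The kernel of $J_1$ is a probability density. Its Fourier transform $(1+|\xi|^{2\alpha})^{-1}$ is continuous at $0$, uniformly in $\alpha\in[\alpha_0,1]$. By Lévy's truncation inequality, the kernel has mass at least $1/2$ in $B(0,r_0)$ for some $r_0=r_0(d,\alpha_0)$.

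Take $t=1$, and put $f=J_1P_1U$ and $v=J_1^\Omega P_1U$. Fix $Q\in\mathcal D_1$, and let $w$ be the capacitary potential of $K=Z\cap3Q$. By (2.2), $f\ge\tau:=\beta_Q/C$ near $3Q$.

We use the following maximum principle twice: a real $g\in X^2$ with $\langle(1+A)g,g_+\rangle\le0$ satisfies $g\le0$.

First take $g=\tau w-f$. Then $g_+$ vanishes near $K$, so $\langle(1+A)g,g_+\rangle=-\langle P_1U,g_+\rangle\le0$. Thus $f-\tau w\ge0$.

Next take $g=v-(f-\tau w)$. Then $(1+A)g=0$ in $\Omega$, and we claim that $g_+\in V$. Approximate $v$ in $X^2$ by real $v_j\in C_c^\infty(\Omega)$. The functions $(v_j-(f-\tau w))_+$ have compact support in $\Omega$, so they lie in $V$. They are bounded in $X^2$ and converge to $g_+$ in $L^2$, which proves the claim. The maximum principle now gives $f-v\ge\tau w$.

Let $Q^*$ be the $r_0$-neighbourhood of $3Q$. Since $w$ is $J_1$ applied to a positive measure on $K$ of mass $c_Q$, we have $\int_{Q^*}w\ge c_Q/2$. Hence $c_Q\beta_Q\lesssim\|f-v\|_{L^2(Q^*)}$. Square, sum over $Q$ and rescale to obtain
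$$t^\alpha b_t\lesssim\|(J_t-J_t^\Omega)P_tU\|\le2\|U-P_tU\|+\|U-J_tU\|+\|U-J_t^\Omega U\|.$$
The lemma follows from (2.3) and the spectral theorem for $A$ and $A_\Omega$, because $\|A^{1/2}U\|=\|A_\Omega^{1/2}U\|=\|DU\|$. ∎

**Lemma 4.4.** $\sum_ta_t^2\lesssim\|DU\|^2$.

*Proof.* We first check that the sum is finite. By (3.9), $a_t\lesssim t^{-\alpha}\|U\|$, which handles large $t$. For small $t$, the function $U$ vanishes on every $Q\in\mathcal D_t$ with $n_Q\ne0$. Then $a_t\lesssim t^{-\alpha}\|P_tU-U\|$, and (2.3) applies.

Let $Q\in\mathcal D_t$ and $I\in\mathcal D_{\varepsilon t}$ with $3I\cap3Q\ne\emptyset$. By (2.2), $\varepsilon^d\beta_Q^2\le C\|P_tU\|_{L^2(I)}^2$. Each $I$ is associated in this way with at most $C$ cubes $Q$. Lemma 3.3 and $n_I\lesssim1$ therefore give
$$\begin{aligned}a_t&\le C_\varepsilon b_t+C\varepsilon^{\alpha_0\theta}(\varepsilon t)^{-\alpha}\Big(\sum_{I\in\mathcal D_{\varepsilon t}}n_I^2\|P_tU\|_{L^2(I)}^2\Big)^{1/2}\\&\le C_\varepsilon b_t+C\varepsilon^{\alpha_0\theta}a_{\varepsilon t}+C_\varepsilon t^{-\alpha}\|P_tU-P_{\varepsilon t}U\|.\end{aligned}$$
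Fix $\varepsilon$ with $C\varepsilon^{\alpha_0\theta}\le1/2$. Take $\ell^2$ norms in $t$, absorb the middle term, and apply Lemma 4.3 and (2.3). ∎

## 5. Proof of Theorem 1

Put $R_t=(1+t^{2\alpha}L)^{-1}1_\Omega$, a contraction on $L^2(\mathbb R^d)$. For $F\in L^2(\mathbb R^d;\mathbb C^d)$, define $\Theta_tF=t^{-\alpha}v$, where $v\in V$ solves $\mathcal A_tv=D^*\mu F$ in $\Omega$. The energy estimate reads
$$t^{-\alpha}\|v\|+\|Dv\|\lesssim\|F\|.\tag{5.1}$$
For $f\in X^2$,
$$t^\alpha\Theta_tDf=f-H_{Z,t}f-R_tf,\tag{5.2}$$
because both sides lie in $V$ and solve $\mathcal A_tv=\mathcal Lf$ in $\Omega$. Our goal is
$$\sum_t\|\Theta_tDu\|^2\lesssim\|Du\|^2\qquad(u\in V).\tag{5.3}$$

**Step 1: high frequencies.** Apply (5.2) to $f=u-P_tu$, and note that $H_{Z,t}u=0$. Proposition 4.1 and (2.3) give
$$\sum_t\|\Theta_t(1-P_t)Du\|^2\lesssim\|Du\|^2\qquad(u\in V).\tag{5.4}$$

**Step 2: off-diagonal decay.** Write $\langle x\rangle=(1+|x|^2)^{1/2}$. We claim that for $Q\in\mathcal D_t$ with centre $x_Q$,
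$$\|\Theta_tF\|_{L^2(Q)}^2\lesssim\int\langle(x-x_Q)/t\rangle^{-d-\alpha_0}|F(x)|^2dx.\tag{5.5}$$
By scaling and translation, take $t=1$ and $x_Q=0$. Put
$$\omega(x)=\langle x/r\rangle^{-(d+\alpha_0)/2},\qquad W=\omega^{-1}[D,\omega^2]\omega^{-1}.$$
We show that $\|W\|_{L^2\to L^2}\lesssim r^{-\alpha}$. By scaling it suffices to take $r=1$. For $\alpha=1$, $W$ is multiplication by the bounded function $2\nabla\log\omega$. For $\alpha<1$, its kernel has modulus
$$c_{d,\alpha}\Big|\frac{\omega(x)}{\omega(y)}-\frac{\omega(y)}{\omega(x)}\Big|\,|x-y|^{-d-\alpha}.$$
If $1/2\le\langle x\rangle/\langle y\rangle\le2$, this is $\lesssim k(x-y)$, because $\log\omega$ is Lipschitz. Otherwise $|x-y|\ge\frac12\max(\langle x\rangle,\langle y\rangle)$, and the kernel is $\lesssim\omega(x)\omega(y)$. Since $\omega\in L^2$, the bound on $W$ follows.

Test the equation for $v=\Theta_1F$ with $\omega^2v\in V$. This gives
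$$\|\omega v\|^2+\langle\mu\omega Dv,\ \omega Dv+W\omega v\rangle=\langle\mu\omega F,\ \omega Dv+W\omega v\rangle.$$
For a large fixed $r$, ellipticity and absorption yield $\|\omega v\|\lesssim\|\omega F\|$. This proves (5.5).

**Step 3: the principal part.** By (5.5), $\Theta_t$ extends to $L^2(\langle x\rangle^{-d-\alpha_0}dx)$, with values in $L^2_{\rm loc}$. This space contains the constants. Define $\gamma_t$ by $\gamma_t\cdot e=\Theta_te$ for $e\in\mathbb C^d$.

Let $F_Q$ be the mean of $F$ over $Q$, and let $\mathbb E_tF=\sum_{Q\in\mathcal D_t}F_Q1_Q$. By (5.5), $\int_Q|\gamma_t|^2\lesssim|Q|$ for $Q\in\mathcal D_t$. Hence $\|\gamma_t\cdot\mathbb E_tF\|\lesssim\|\mathbb E_tF\|$.

Put $\kappa=\alpha_0/4$. Apply (5.5) to $F-F_Q$, use Jensen's inequality and sum over $Q$:
$$\|\Theta_tF-\gamma_t\cdot\mathbb E_tF\|^2\lesssim\int\langle y\rangle^{-d-\alpha_0}\|F(\cdot+ty)-F\|^2dy\lesssim t^{2\kappa}\|F\|_{\dot H^\kappa}^2.$$
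If $g=\mathbb E_tg$, then $\|g(\cdot+y)-g\|^2\lesssim\min(1,|y|/t)\|g\|^2$. Since $\kappa<1/2$, it follows that
$$\|g\|_{\dot H^\kappa}\lesssim t^{-\kappa}\|g\|,\qquad\text{and by duality}\qquad\|\mathbb E_tF\|\lesssim t^{-\kappa}\|F\|_{\dot H^{-\kappa}}.\tag{5.6}$$
Consequently,
$$\|\Theta_tP_tF-\gamma_t\cdot\mathbb E_tF\|\lesssim t^\kappa\|P_tF\|_{\dot H^\kappa}+t^{-\kappa}\|(1-P_t)F\|_{\dot H^{-\kappa}}.$$
Plancherel's theorem now gives, for all $F\in L^2$,
$$\sum_t\|\Theta_tP_tF-\gamma_t\cdot\mathbb E_tF\|^2\lesssim\|F\|^2.\tag{5.7}$$

**Step 4: test functions.** Let $Q\in\mathcal D_\ell$ and let $e\in\mathbb C^d$ be a unit vector. We construct $b$ such that
$$\|b\|^2\le C_0|Q|,\qquad|b_Q-e|\le\tfrac14,\qquad\sum_{t\le\ell}\|\gamma_t\cdot\mathbb E_tb\|^2\le C_1|Q|.\tag{5.8}$$
For a small dyadic $\varepsilon$, put
$$\tau=\varepsilon\ell,\qquad F=e1_Q,\qquad v=\tau^\alpha\Theta_\tau F\in V,\qquad b=F-Dv.$$
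The first property follows from (5.1). So does
$$\|Dv\|_{\dot H^{-\kappa}}\le\|v\|^{\kappa/\alpha}\|Dv\|^{1-\kappa/\alpha}\lesssim\tau^\kappa|Q|^{1/2}.$$
By (5.6), $|(Dv)_Q|\lesssim\varepsilon^\kappa$. Fix $\varepsilon$ so that the second property holds.

In $\Omega$ we have $D^*\mu b=\tau^{-2\alpha}v$. Thus $\Theta_tb=t^\alpha\tau^{-2\alpha}R_tv$, and $\|\Theta_tb\|\lesssim(t/\tau)^\alpha|Q|^{1/2}$. By (5.6), $\|(1-P_t)F\|\lesssim(t/\ell)^\kappa|Q|^{1/2}$. Insert these two bounds and (5.4) into
$$\Theta_tP_tb=\Theta_tb-\Theta_t(1-P_t)F+\Theta_t(1-P_t)Dv.$$
This gives $\sum_{t\le\ell}\|\Theta_tP_tb\|^2\lesssim|Q|$. The third property now follows from (5.7).

**Step 5: the Carleson estimate.** Put $\rho=1/(8C_0)$. Let $Q_j$ be the maximal dyadic cubes $I\subset Q$ with
$$\operatorname{Re}(\bar e\cdot b_I)<\tfrac12+\rho|b_I|^2,$$
and let $Q^\circ=Q\setminus\bigcup_jQ_j$. By (5.8),
$$\tfrac34|Q|\le\operatorname{Re}\int_Q\bar e\cdot b\le\tfrac12|Q|+\tfrac18|Q|+(C_0|Q||Q^\circ|)^{1/2}.$$
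Hence $|Q^\circ|\ge|Q|/(64C_0)$.

If a dyadic cube $I\subset Q$ lies in no $Q_j$, then $\operatorname{Re}(\bar e\cdot b_I)\ge1/2$ and $|b_I|\le1/\rho$. It follows that $|\gamma\cdot b_I|\ge|\gamma|/4$ for every $\gamma$ in the cone
$$\Gamma_e=\{\gamma\ne0:\ |\gamma/|\gamma|-\bar e|\le\rho/4\}.$$

Fix scales $t_0\le t_1$, and set
$$\Sigma(Q)=\sum_{t_0\le t\le\ell(Q)}\int_Q|\gamma_t|^21_{\Gamma_e}(\gamma_t),\qquad\Sigma_*=\sup_{\ell(Q)\le t_1}\frac{\Sigma(Q)}{|Q|}<\infty.$$
We have shown that $\Sigma(Q)\le16C_1|Q|+\sum_j\Sigma(Q_j)$. Therefore
$$\Sigma_*\le16C_1+\Big(1-\frac1{64C_0}\Big)\Sigma_*,$$
so $\Sigma_*\lesssim1$, independently of $t_0$ and $t_1$.

A bounded number of cones $\Gamma_e$ cover $\mathbb C^d\setminus\{0\}$. Thus $\sum_{t\le\ell(Q)}\int_Q|\gamma_t|^2\lesssim|Q|$ for all dyadic $Q$. The dyadic Carleson embedding theorem gives $\sum_t\|\gamma_t\cdot\mathbb E_tF\|^2\lesssim\|F\|^2$. Together with (5.4) and (5.7), this proves (5.3).

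**Step 6: conclusion.** The operator $L$ is injective, since $D$ is injective on $X^2$. By (2.1), (5.2) and (5.3), $\|L^{1/2}u\|\lesssim\|Du\|$ on $\operatorname{dom}L$. This space is dense in $V$. So $V\subset\operatorname{dom}L^{1/2}$, and the bound holds on $V$.

The same applies to $L^*$, whose coefficients are $\mu^*$. For $u\in\operatorname{dom}L$ we get
$$\lambda\|Du\|^2\le|\langle L^{1/2}u,(L^*)^{1/2}u\rangle|\lesssim\|L^{1/2}u\|\,\|Du\|.$$
Since $\operatorname{dom}L$ is a core for $L^{1/2}$, the reverse inclusion and the lower bound follow. ∎

## 6. Changing the order

In this section, implicit constants depend only on $\lambda,\Lambda$. Put $L=SBS$.

By a *half-line* we mean a set $J\subset(0,\infty)$, possibly empty, such that $r\in J$ and $r'>r$ imply $r'\in J$. Put $E_J=1_J(S)$. Let $\Pi_Jf$ be the unique element of $\operatorname{ran}E_J$ with $E_JB(f-\Pi_Jf)=0$. Lax–Milgram and uniqueness give
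$$\|\Pi_Jf\|\le\lambda^{-1}\|E_JBf\|,\qquad\Pi_JE_J=E_J,\qquad\Pi_J\Pi_{J'}=\Pi_{J\cap J'}.\tag{6.1}$$

Write $E_k,\Pi_k$ when $J=[2^k,\infty)$, and put $\Delta_k=\Pi_k-\Pi_{k+1}$. These operators are analogous to the adapted martingale differences of Coifman, Jones and Semmes [8]. By (6.1), $\Pi_k\to0$ strongly as $k\to\infty$, and $\Pi_k\to1$ strongly as $k\to-\infty$. Hence $f=\sum_k\Delta_kf$.

**Lemma 6.1.** *For $u\in\operatorname{dom}L$, whether or not the Kato property holds,*
$$\|L^{1/2}u\|^2\simeq\sum_k\|\Delta_kSu\|^2.$$

*Proof.* Define $T_jf=2^jv$, where $v\in\operatorname{dom}S$ solves
$$4^j\langle v,\varphi\rangle+\langle BSv,S\varphi\rangle=\langle Bf,S\varphi\rangle\qquad(\varphi\in\operatorname{dom}S).$$
Then $T_j$ is bounded, and $T_jSu=2^j(u-(1+4^{-j}L)^{-1}u)$. By (2.1) with $\alpha=1$, we have $\|L^{1/2}u\|^2\simeq\sum_j\|T_jSu\|^2$.

*Upper bound.* Let $g=\Delta_kSu$. Then $g\in\operatorname{ran}E_k$ and $E_{k+1}Bg=0$. So $w=S^{-1}g$ lies in $\operatorname{dom}L$, with
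$$\|w\|\le2^{-k}\|g\|,\qquad\|Lw\|=\|SBg\|\le2^{k+1}\Lambda\|g\|.$$
Therefore
$$\|T_jg\|\le\min(2^{j+1}\|w\|,\,2^{-j}\|Lw\|)\lesssim2^{-|j-k|}\|g\|.$$
Sum over $k$ and apply Young's inequality on $\mathbb Z$.

*Lower bound.* Put $v=(1+4^{-k}L)^{-1}u$, so that $Lv=4^k(u-v)$. Since $\Delta_kE_{k+1}=0$,
$$\|\Delta_kS(u-v)\|\lesssim\|(1-E_{k+1})S(u-v)\|\lesssim2^k\|u-v\|.$$
By (6.1),
$$\|\Delta_kSv\|\lesssim\|E_kBSv\|\le2^{-k}\|Lv\|=2^k\|u-v\|.$$
Thus $\|\Delta_kSu\|\lesssim\|T_kSu\|$. ∎

**Proof of Theorem 2.** The space $S(\operatorname{dom}L)$ is dense. By the hypothesis and Lemma 6.1, every $f$ satisfies
$$C_*^{-2}\|f\|^2\lesssim\sum_k\|\Delta_kf\|^2\lesssim C_*^2\|f\|^2.\tag{6.2}$$

The sets $J_j=\{\phi\ge2^j\}$ are half-lines. The differences associated with the pair $(\phi(S),B)$ are therefore $\Delta_j'=\Pi_{J_j}-\Pi_{J_{j+1}}$. By (6.1), $\Delta_j'$ commutes with $\Delta_k$, and their product vanishes unless $J_j\setminus J_{j+1}$ meets $[2^k,2^{k+1})$.

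For fixed $k$, the doubling condition allows at most $n=2+\log_2N$ such indices $j$. Since $\Delta_kf=\sum_j\Delta_j'\Delta_kf$ and $\|\Delta_j'\|\lesssim1$,
$$n^{-1}\|\Delta_kf\|^2\le\sum_j\|\Delta_k\Delta_j'f\|^2\lesssim n\|\Delta_kf\|^2.$$
Sum over $k$, and apply (6.2) to $f$ and to each $\Delta_j'f$. This gives
$$n^{-1}C_*^{-4}\|f\|^2\lesssim\sum_j\|\Delta_j'f\|^2\lesssim nC_*^4\|f\|^2.$$
Lemma 6.1, applied to $(\phi(S),B)$, now gives the claimed estimate on the domain of $\phi(S)B\phi(S)$. That domain is a core both for the square root and for $\phi(S)$, so these two operators have the same domain. ∎

**Proof of Corollary 3.** Let $S=(-\Delta_\Omega)^{1/2}$. The operator $\nabla S^{-1}$ extends to an isometry $\mathcal R:L^2(\Omega)\to L^2(\Omega;\mathbb C^d)$, and the spectral fractional gradient is $\mathcal RS^\alpha$. For $\Omega=\mathbb R^d$ it equals $\nabla^\alpha$.

With $B=\mathcal R^*\mu\mathcal R$ we have $SBS=L_{1,\Omega}$. This operator has the Kato property by Theorem 1, or by [1] when $\Omega=\mathbb R^d$. Apply Theorem 2 with $\phi(r)=r^\alpha$ and $N=2^\alpha$. ∎

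**Scope.** Theorem 1 concerns pure Dirichlet conditions. For $\Omega\ne\mathbb R^d$, uniformity as $\alpha\to0$ is proved here only for the spectral realization in Corollary 3.
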